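\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{questintro}{Question}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{conv}[lemma]{Convention}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\St}{\mathrm{St}}
\newcommand{\nest}{\sqsubset}
\newcommand{\trans}{\pitchfork}

\begin{document}

\title{Extra-large type Artin groups are Helly}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Artin group of large and hyperbolic type, and in particular every Artin group of extra-large type, acts geometrically on a Helly graph. As a consequence, these groups act geometrically on spaces with convex geodesic bicombings.

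The proof starts from the blow-up of the commutation graph by quasimorphisms, due to Hagen--Martin--Sisto. Taking the quasimorphisms to be counting functions, we build an $\ell^1$--type metric whose discrete injective hull is locally finite and cocompact.
\end{abstract}

\tableofcontents

\section*{Introduction}

\subsection*{Helly geometry of Artin groups}
A connected graph is \emph{Helly} if every family of pairwise intersecting balls has a common vertex. A group is \emph{Helly} if it acts properly and cocompactly on a locally finite Helly graph. This is a strong form of non-positive curvature, enjoyed by hyperbolic groups and cocompactly cubulated groups. It implies biautomaticity, the Farrell--Jones conjecture, and a geometric action on a space with a convex geodesic bicombing. The theory was developed by Chalopin--Chepoi--Genevois--Hirai--Osajda \cite{CCGHO}, whose list of open problems includes the following.

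\begin{questintro}
Which Artin groups are Helly?
\end{questintro}

Huang--Osajda proved that Artin groups of type FC are Helly \cite{HO:Helly}. An Artin group of large type is of type FC exactly when its presentation graph has no triangles. Beyond type FC, Haettel--Huang showed that $A_\Gamma\times\Z$ is Garside, hence Helly, for certain graphs $\Gamma$ \cite{HH}. This does not decide the question for $A_\Gamma$, since the Helly property does not pass to direct factors, even among crystallographic groups \cite{Hoda}. To our knowledge, no large-type Artin group whose graph contains a triangle was known to be Helly.

We answer the question for the following class, with no restriction on the underlying graph.

\begin{theoremalph}\label{thm:main}
Every Artin group of large and hyperbolic type is Helly.
\end{theoremalph}

The hypothesis says that all labels are at least $3$ and that no triangle has all three labels equal to $3$. It therefore holds for all Artin groups of extra-large type. Combining Theorem~\ref{thm:main} with the results cited below gives:

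\begin{coralph}\label{cor:main}
Let $A_\Gamma$ be an Artin group of large and hyperbolic type.
\begin{enumerate}
\item $A_\Gamma$ acts geometrically on a proper injective metric space of finite combinatorial dimension, which carries an invariant, consistent, convex geodesic bicombing \cite[Theorem 1.5]{CCGHO}, \cite{DL}.
\item A finitely generated group that is hyperbolic relative to such Artin groups is Helly \cite{OV}.
\end{enumerate}
\end{coralph}

The first item is a substitute for a CAT(0) structure. Such structures exist for large-type groups on three generators \cite{BM} and when all labels are at least $5$ \cite{Haettel}. We know of none for general extra-large groups, and a recent preprint constructs an Artin group that is not CAT(0) \cite{OAI}.

\subsection*{From coarse to exact}
The groups in Theorem~\ref{thm:main} are systolic \cite{HO:sys}, and Hagen--Martin--Sisto proved that they are hierarchically hyperbolic \cite{HMS}. By Haettel--Hoda--Petyt \cite{HHP}, a hierarchically hyperbolic group has an invariant $\ell^\infty$--type metric in which balls satisfy the Helly property up to bounded error. The error cannot be removed in general: Hughes--Valiunas found a hierarchically hyperbolic group that is not Helly \cite{HV}.

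What is missing is a finiteness property. Every integer-valued metric embeds in a canonical Helly graph, its discrete injective hull, but this graph need not be locally finite. Local finiteness depends on the exact values of the metric. We use the following condition: when a point $o$ lies roughly between $x$ and $y$, the Gromov product $(x|y)_o$ should depend on $y$ only through a finite amount of information. This is a relative of the finiteness of cone types used by Lang \cite{Lang}, and it replaces the stable intervals of \cite{Lang,CCGHO,OV}.

\subsection*{Quasimorphisms, and strategy of proof}
The group $A_\Gamma$ acts on its \emph{commutation graph} $Y$. Each vertex $u$ of $Y$ is a cyclic subgroup $Z_u$ whose centraliser is quasi-isometric to the product of a tree and a line. The key idea of \cite{HMS} is to take the line coordinate from a quasimorphism that is non-zero on $Z_u$ and vanishes on $Z_v$ for every neighbour $v$. Any such quasimorphism will do. The idea also appears in \cite{HRSS}, and Mangioni used the freedom of choice to vary coarse medians \cite{Mangioni}. We use that freedom to gain exact control of a metric.

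\medskip
\noindent\textit{Step 1:} We choose counting quasimorphisms in the sense of Brooks \cite{Brooks}, so that their defects can be read off locally. This is in the spirit of the regular cocycles of Neumann--Reeves \cite{NR}. The same counting gives a length function on each tree for which every neighbouring $Z_v$ has speed exactly one.

\medskip
\noindent\textit{Step 2:} We give each centraliser the $\ell^1$--sum of its two coordinates, and glue the centralisers along $Y$, charging a large fixed cost for each one used. Since the speeds match, cheapest routes follow local geodesics of $Y$.

\medskip
\noindent\textit{Step 3:} Suppose $o$ is between $x$ and $y$. A cheapest route can avoid $o$ only by going around a large rectangle in a centraliser. Applying powers of central elements shrinks the rectangle without changing $(x|y)_o$. The route then passes near $o$, and Step 1 gives the finiteness property.

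\medskip
\noindent\textit{Step 4:} Since the group has rank two, balls of this $\ell^1$--type metric are coarsely Helly. This is a coarse version of the fact that median graphs without $3$--cubes satisfy the bipartite form of the Helly property \cite{Bandelt}.

\medskip
The choice of $\ell^1$ matters. In the $\ell^\infty$--product of a tree and a line, $o$ is between any point far below it and any point far above it, so we would need to control the defect on all triples of the tree. In the $\ell^1$--product we only meet triples that are aligned in the tree.

\subsection*{Outline of the paper}
Section~\ref{sec:criterion} proves a criterion for a group to be Helly. Section~\ref{sec:background} collects what we need from \cite{HMS}. Section~\ref{sec:blowup} constructs the quasimorphisms, and Section~\ref{sec:chain} the metric. Section~\ref{sec:geometry} verifies the criterion and ends with the proof of Theorem~\ref{thm:main}.

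\section{A metric criterion for the Helly property}\label{sec:criterion}

We write $(x|y)_o=\frac12\big(d(o,x)+d(o,y)-d(x,y)\big)$.

\begin{thm}\label{thm:criterion}
Let $G$ act freely and isometrically, with finitely many orbits, on a metric space $(X,d)$ with integer distances and finite balls. Suppose there are an integer $C\ge1$ and a map $\mu\colon X^3\to X$ with the following properties.
\begin{enumerate}[(I)]
\item \textbf{(Rough geodesics.)} For $0\le s\le d(x,y)$ there is $z$ with $|d(x,z)-s|\le C$ and $d(x,z)+d(z,y)\le d(x,y)+C$.
\item \textbf{(Medians.)} If $m=\mu(x_1,x_2,x_3)$, then $(x_i|x_j)_m\le C$ for $i\ne j$.
\item \textbf{(Rank two.)} For all $o,x_1,x_2,x_3$, the point $\mu(o,\mu(o,x_1,x_2),x_3)$ is within $C$ of $\mu(o,x_i,x_j)$ for some $i\ne j$.
\item \textbf{(Finitely many types.)} For all $o\in X$ and $r\geq0$ there is a map $\theta$ from $X$ to a finite set such that, if $\theta(y)=\theta(y')$ and $(x|y)_o,(x|y')_o\le r$, then $(x|y)_o=(x|y')_o$.
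\end{enumerate}
Then $G$ is Helly.
\end{thm}

\begin{proof}
Expanding the three inequalities in (II) gives
\begin{equation}\label{eq:median}
\big|d(o,\mu(o,x,y))-(x|y)_o\big|\le 2C .
\end{equation}

\textbf{The hull.} This construction is classical, see \cite{CCGHO}. Call $f\colon X\to\Z$ \emph{admissible} if $f(x)+f(y)\ge d(x,y)$ for all $x,y$. Every admissible function lies above a minimal one, and the minimal ones are those satisfying
\[f(x)=\max_y\big(d(x,y)-f(y)\big)\quad\text{for all }x.\]
Let $\mathcal H$ be the set of minimal functions. Each is $1$--Lipschitz, so $|f(y)-d(o,y)|\le f(o)$ for all $o,y$. Thus $\|\cdot\|_\infty$ defines a metric on $\mathcal H$.

Suppose $f_i\in\mathcal H$ and integers $r_i\ge0$ satisfy $\|f_i-f_j\|_\infty\le r_i+r_j$. Then $\min_i(f_i+r_i)$ is admissible, so it lies above some $f\in\mathcal H$. The formula above turns $f\le f_i+r_i$ into $f\ge f_i-r_i$, so $\|f-f_i\|_\infty\le r_i$ for all $i$. Join elements of $\mathcal H$ at distance $1$. The property just proved shows that the graph metric is $\|\cdot\|_\infty$ and that the graph is Helly. The group $G$ acts on it.

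\textbf{Every $f\in\mathcal H$ has minimum less than $37C$.} Let $o$ minimise $f$, and put
\[A=\{x: d(o,x)-f(x)\ge f(o)-18C\}\neq\emptyset.\]
Admissibility gives $(x|x')_o\ge f(o)-18C$ for all $x,x'\in A$. Choose $x_1,x_2\in A$ minimising $a=(x_1|x_2)_o$, and let $m=\mu(o,x_1,x_2)$. For $x\in A$, (III) and \eqref{eq:median} give $(m|x)_o\ge a-5C\ge d(o,m)-7C$. Hence
\[d(m,x)\le d(o,x)-d(o,m)+14C .\]
Suppose $d(o,m)\ge17C$. By (I) there is $z$ with $d(o,z)\le18C$ and $d(z,m)\le d(o,m)-15C$. For $x\in A$ we get $d(z,x)<d(o,x)$, so $d(z,x)-f(x)<f(o)$. For $x\notin A$ the last inequality follows from $d(o,z)\le 18C$. Thus $f(z)<f(o)$, a contradiction. So $d(o,m)<17C$, and $f(o)\le a+18C<37C$.

\textbf{Only finitely many $f\in\mathcal H$ have $f(o)\le R$.} Fix $o$ and $R$, and let $s=R+5C$. Let $\theta'(y)$ record the value $\theta(y)$ from (IV) for $r=s+2C$, together with the function $z\mapsto d(z,y)-d(o,y)$ on the ball of radius $s+C$ about $o$. The map $\theta'$ takes finitely many values. We claim that
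\begin{equation}\label{eq:types}
(x|y)_o\le R\ \text{ and }\ \theta'(y)=\theta'(y')\quad\Longrightarrow\quad (x|y')_o=(x|y)_o .
\end{equation}
By (IV), it suffices to rule out $(x|y')_o>s+2C$. In that case $m=\mu(o,x,y')$ has $d(o,m)\ge s$. By (I) there is $z$ with $d(o,z)\le s+C$ and $d(z,m)\le d(o,m)-s+2C$. By (II), the inequality $d(z,w)\le d(o,w)-s+4C$ holds for $w=x$ and $w=y'$, hence also for $w=y$. This gives $(x|y)_o\ge s-4C>R$, a contradiction.

For $f\in\mathcal H$ with $f(o)\le R$, let $\tilde f=f-d(o,\cdot)$. It takes values in $[-R,R]$, and
\[\tilde f(x)=\max_y\big(-2(x|y)_o-\tilde f(y)\big).\]
Record the minimum of $\tilde f$ on each fibre of $\theta'$. There are finitely many possible records. Suppose $f$ and $f'$ have the same one. Given $x$, let $y$ realise the maximum for $f$, so that $(x|y)_o\le R$. Choose $y'$ in the fibre of $y$ with $\tilde f'(y')\le\tilde f(y)$. By \eqref{eq:types}, $\tilde f'(x)\ge\tilde f(x)$. By symmetry $f=f'$.

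\textbf{Conclusion.} The last two steps show that $\mathcal H$ is locally finite and has finitely many orbits of vertices. The stabiliser of $f$ acts freely on the finite set where $f$ is minimal, so it is finite.
\end{proof}

\section{Background on Artin groups and commutation graphs}\label{sec:background}

Statements from \cite{HMS} are numbered as in the first arXiv version.

\subsection{The commutation graph}
Let $\Gamma$ be a finite simplicial graph with edges labelled by integers $m_{ab}\ge2$. The \textbf{Artin group} $A_\Gamma$ is generated by the vertices of $\Gamma$. For each edge $ab$, it has a relation equating the two alternating words of length $m_{ab}$ in $a$ and $b$. It has \textbf{large} (respectively \textbf{extra-large}) \textbf{type} if all labels are at least $3$ (respectively $4$). It has \textbf{hyperbolic type} if the corresponding Coxeter group is hyperbolic.

\begin{conv}\label{conv:G}
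Until the proof of Theorem~\ref{thm:main}, the group $G=A_\Gamma$ has large and hyperbolic type, and $\Gamma$ is connected with at least three vertices. The homomorphism $\chi\colon G\to\Z$ sends each generator to $1$.
\end{conv}

The \textbf{commutation graph} $Y$ has a vertex $u$ for each subgroup $Z_u$ that is conjugate to some $\langle a\rangle$, or to the centre of $\langle a,b\rangle$ for some edge $ab$. These subgroups are infinite cyclic. Distinct vertices are adjacent, written $u\sim v$, when the subgroups commute. Let $\St(u)$ consist of $u$ and its neighbours, and let $N_u$ be the stabiliser of $u$. Let $z_u$ be the generator of $Z_u$ with $\chi(z_u)>0$, so that $z_{gu}=gz_ug^{-1}$.

\begin{prop}[{\cite[Lemmas 2.3, 2.27--2.29, 3.5, 3.8--3.13, 3.21]{HMS}}]\label{prop:Y}
\leavevmode
\begin{enumerate}
\item $Y$ is connected and hyperbolic, and has no cycles of length $3$ or $4$. The action of $G$ has no inversions and finitely many orbits of edges.
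\item $N_u$ is the centraliser of $z_u^k$ for every $k\neq0$. The quotient $N_u/Z_u$ is finitely generated and virtually free.
\item If $u\sim v$, then $N_u\cap N_v=Z_u\times Z_v$.
\end{enumerate}
\end{prop}

\subsection{Base trees}
For each $u$, choose a locally finite tree $B_u$ on which $N_u/Z_u$ acts properly, cocompactly and without inversions. We do this $G$--equivariantly, by choosing for orbit representatives and translating. For $v\sim u$, the element $z_v$ is hyperbolic on $B_u$. When $u$ is understood, we write $A_v$ for its oriented axis and $\tau_v$ for its translation length. Only finitely many translation lengths occur.

\begin{lemma}\label{lem:axes}
There is $n\geq1$ such that, in each $B_u$, the axes of distinct neighbours of $u$ have no common segment of length $n$.
\end{lemma}

\begin{proof}
Let $s$ bound the orders of the vertex stabilisers in $N_u/Z_u$. Suppose $A_v$ and $A_w$ share a segment of length $s\tau_v\tau_w$. Let $g,g'$ be the powers of $z_v,z_w$ that translate along it by $\tau_v\tau_w$ in the same direction. The elements $g^{-j}g'^j$, for $0\le j\le s$, fix its first vertex, so two of them agree modulo $Z_u$. Hence $g^k\in g'^kZ_u$ for some $k\ne0$, and $z_w$ centralises a non-trivial power of $z_v$. By Proposition~\ref{prop:Y}, $z_w$ commutes with $z_v$. Since $Y$ has no triangles, $v=w$.
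\end{proof}

Let $\widehat B_u$ be obtained from $B_u$ by coning off each axis $A_v$. We use two facts about it. First, geodesics of $B_u$ are uniformly Hausdorff close in $\widehat B_u$ to geodesics with the same endpoints \cite[Proposition 2.5]{KR}. Second, if vertices $a,b$ of $B_u$ are at distance at most $k$ in $\widehat B_u$, then $[a,b]$ is covered by at most $k$ edges and axes. Indeed, the edges and axes used by a path from $a$ to $b$ form a connected subset of the tree.

\subsection{Hierarchical structures from quasimorphisms}
A hierarchically hyperbolic group structure \cite{BHS} consists of uniformly hyperbolic spaces $V$, called \emph{domains}, with projections $\pi_V$ from $G$. The projections are uniformly coarsely Lipschitz and coarsely equivariant. We write $d_V(x,y)$ for the distance between projections, and $[x,y]_V$ for a geodesic joining them. Two distinct domains are nested ($\nest$), orthogonal ($\perp$) or transverse ($\trans$). If $U\nest V$ or $U\trans V$, there is a uniformly bounded set $\rho^U_V\subset V$, and these sets are coarsely equivariant. For some constant $E$, the following hold.
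\begin{itemize}
\item \textbf{Consistency.} If $U\trans V$, then each $x$ has $d_U(x,\rho^V_U)\le E$ or $d_V(x,\rho^U_V)\le E$.
\item \textbf{Bounded geodesic image.} If $U\nest V$ and $d_U(x,y)>E$, then $[x,y]_V$ passes within $E$ of $\rho^U_V$.
\item \textbf{Partial realisation.} For each $U$ there is $x$ with $d_V(x,\rho^U_V)\le E$ whenever $U\nest V$ or $U\trans V$.
\item \textbf{Uniqueness.} A bound on all the $d_V(x,y)$ gives a bound on the word distance from $x$ to $y$.
\item \textbf{Medians} \cite[Section 7]{BHS}\textbf{.} Any $x,y,z$ have a median $\mu(x,y,z)$, which projects in each $V$ within $E$ of all three sides of the projected triangle.
\end{itemize}

The next lemma is standard.

\begin{lemma}[Crossing]\label{lem:crossing}
There is $M_0$ such that $U\perp V$ whenever four points satisfy
\[d_U([a,b]_U,[c,e]_U)\ge M_0\quad\text{and}\quad d_V([a,c]_V,[b,e]_V)\ge M_0.\]
\end{lemma}

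\begin{proof}
Take $M_0$ large. The case $U=V$ is excluded by thinness of quadrilaterals. Suppose $V\nest U$ or $V\trans U$. Then $\rho^V_U$ is far from one of the two geodesics in $U$, say $[a,b]_U$. Bounded geodesic image, or consistency, bounds $d_V(a,b)$, contradicting the second inequality. The case $U\nest V$ is symmetric.
\end{proof}

\begin{thm}[Hagen--Martin--Sisto]\label{thm:HMS}
Let $\psi_u\colon N_u\to\R$ be a $G$--equivariant family of homogeneous quasimorphisms with $\psi_u(z_u)\ne0$, and $\psi_u(z_v)=0$ for $v\sim u$. Then $G$ has a hierarchically hyperbolic group structure whose domains, apart from uniformly bounded ones, are the following.
\begin{enumerate}[(i)]
\item A domain $S$, equivariantly quasi-isometric to $Y$.
\item For each $u$, a domain $L_u$. It is $N_u$--equivariantly quasi-isometric to a Cayley graph of $N_u$ on which $\psi_u$ is a quasi-isometry to $\R$.
\item For each $u$ with $\widehat B_u$ unbounded, a domain $T_u$, which is $N_u$--equivariantly quasi-isometric to $\widehat B_u$.
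\end{enumerate}
All $L_u$ and $T_u$ are nested in $S$, and $L_u\perp T_u$. If $u\sim v$, then $L_u\perp L_v$ and $L_u\nest T_v$. All other pairs of these domains are transverse.
\end{thm}

This is \cite[Theorem 6.15]{HMS}, together with Lemmas 5.13, 6.3 and 6.4 there. That paper uses its quasimorphisms only through the axioms of \emph{blow-up data}, as it points out in Section 4.1. The construction in its Lemmas 4.2, 4.4 and 4.5, based on \cite[Lemma 4.15]{ABO}, turns any family $(\psi_u)$ as above into blow-up data. For (iii), Lemma 5.13 identifies $T_u$ with a graph on which $N_u$ acts cocompactly with maximal stabilisers $Z_u\times Z_v$. By \cite[Theorem 5.1]{CC}, both this graph and $\widehat B_u$ are equivariantly quasi-isometric to the Cayley graph of $N_u$ with these subgroups coned off.

From now on, ``domain'' means one of those in (i)--(iii). When $\widehat B_u$ is bounded we put $d_{T_u}=0$. No three domains are pairwise orthogonal, because $Y$ has no triangles.

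\section{The blow-up}\label{sec:blowup}

We call a constant \emph{uniform} if it depends only on $G$ and on choices already fixed. We write $a\approx b$ if $|a-b|$ is uniformly bounded. Equivariant constructions give uniform constants, since $Y$ has finitely many orbits of edges.

\subsection{Counting quasimorphisms}
Let $\mathcal O$ be a set of orbit representatives of edges of $Y$, and let $X=G\times\mathcal O$. The group $G$ acts freely on $X$, with finitely many orbits. Maps defined on $G$, such as $\chi$ and the projections, extend to $X$ through the first factor.

The point $(g,e)$ \emph{lies over} the edge $ge$. The points over an edge $uv$ form the \textbf{flat} $X_{uv}$, which is a single orbit of $Z_u\times Z_v$. Put
\[P_u=\bigcup_{v\sim u}X_{uv}.\]
The group $N_u$ has finitely many orbits on $P_u$. Each point of $X$ lies in exactly two of the sets $P_u$, and their indices are adjacent. Choose equivariantly maps $p\mapsto\bar p$ from $P_u$ to the vertices of $B_u$, sending $X_{uv}$ into $A_v$.

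\begin{defn}[Coordinates on $P_u$]\label{def:D}
A \textbf{window} is an oriented geodesic of length $n$ in $B_u$, where $n$ is as in Lemma~\ref{lem:axes}. A window $s$ lies in at most one axis. If it lies in $A_v$, put
\[\beta(s)=\frac1{\tau_v},\qquad \alpha(s)=\pm\frac{\chi(z_v)}{\chi(z_u)\,\tau_v},\]
with the positive sign when the orientations agree. Otherwise put $\beta(s)=1$ and $\alpha(s)=0$. For $p,q\in P_u$, define
\[\ell_u(p,q)=\sum_s\beta(s),\qquad \varphi_u(p,q)=\frac{\chi(q)-\chi(p)}{\chi(z_u)}-\sum_s\alpha(s),\qquad D_u=\ell_u+|\varphi_u|,\]
where $s$ runs over the windows of the oriented geodesic $[\bar p,\bar q]$. For $c\in P_u$, let
\[\Delta_c(p,q)=D_u(p,c)+D_u(c,q)-D_u(p,q).\]
\end{defn}

These functions are $G$--equivariant and take values in $\frac1N\Z$, for a fixed integer $N$. The function $\varphi_u$ is antisymmetric, and $\ell_u$ and $D_u$ are symmetric.

\begin{lemma}\label{lem:basic}
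For $p,q,c\in P_u$, $k\in\Z$ and $v\sim u$:
\begin{enumerate}
\item $\varphi_u(p,c)+\varphi_u(c,q)\approx\varphi_u(p,q)$;
\item $\varphi_u(p,z_u^kq)=\varphi_u(p,q)+k$, and $\varphi_u(p,z_v^kp)\approx0$;
\item $\Delta_c(p,q)$ is uniformly bounded below, and $D_u(p,\cdot)$ has finite sublevel sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Cutting a geodesic at a vertex destroys at most $n$ windows, and reversing a window negates $\alpha$. Applying this to the tripod spanned by $\bar p,\bar q,\bar c$ gives (1). It also gives
\begin{equation}\label{eq:defect}
\Delta_c(p,q)\approx 2b+\big(|s|+|t|-|s+t|\big),
\end{equation}
where $b$ is the total $\beta$--weight of $[\bar c,\bar p]\cap[\bar c,\bar q]$, $s=\varphi_u(p,c)$ and $t=\varphi_u(c,q)$. Both summands are non-negative.

The first part of (2) holds because $z_u$ acts trivially on $B_u$. For the second, $[\bar p,z_v^k\bar p]$ runs to $A_v$, follows it for length $|k|\tau_v$, and leaves along a reversed translate of its first part. Up to uniform error, the first and last parts cancel each other and the middle part cancels the $\chi$--term.

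Finally, a bound on $\ell_u(p,q)$ confines $q$ to finitely many $Z_u$--orbits. A bound on $|\varphi_u(p,q)|$ then leaves finitely many points in each.
\end{proof}

The next lemma is the reason for choosing counting functions.

\begin{lemma}[Germs]\label{lem:germs}
For $c\in P_u$ and $C_0\ge0$, there is a map $\sigma$ from $P_u$ to a finite set such that $\Delta_c(p,q')=\Delta_c(p,q)$ whenever $\Delta_c(p,q)\le C_0$ and $\sigma(q')=\sigma(q)$.
\end{lemma}

\begin{proof}
Let $B$ be large compared with $C_0$. Let $\sigma(q)$ record the first $B$ edges of $[\bar c,\bar q]$ (all of them, if there are fewer), and the number $\varphi_u(c,q)$ truncated to $[-B,B]$.

Suppose $\Delta_c(p,q)\le C_0$. By \eqref{eq:defect}, the length of $[\bar c,\bar p]\cap[\bar c,\bar q]$ is bounded in terms of $C_0$, so it is less than $B-n$. Consider the two quantities
\[\ell_u(p,c)+\ell_u(c,q)-\ell_u(p,q)\quad\text{and}\quad \varepsilon=\varphi_u(p,q)-\varphi_u(p,c)-\varphi_u(c,q).\]
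In each, the windows lying beyond the centre of the tripod on the way to $\bar q$ cancel. The remaining windows involve only the first $B$ edges of $[\bar c,\bar q]$. So neither quantity changes when $q$ is replaced by $q'$.

It remains to consider $|s|+|t|-|s+t+\varepsilon|$, with $s,t$ as in \eqref{eq:defect}. If $|t|<B$, then $t$ is unchanged. If $t\ge B$, then \eqref{eq:defect} bounds $s$ from below in terms of $C_0$. So for every value $t\geq B$ we have $s+t+\varepsilon\ge0$, and the expression equals $|s|-s-\varepsilon$. The case $t\le-B$ is symmetric.
\end{proof}

\subsection{Heights}
By Lemma~\ref{lem:basic}, $g\mapsto\varphi_u(p,gp)$ is a quasimorphism on $N_u$. Its homogenisation $\psi_u$ does not depend on $p\in P_u$. It satisfies $\psi_u(z_u)=1$, and $\psi_u(z_v)=0$ for $v\sim u$.

\begin{conv}
We fix the structure given by Theorem~\ref{thm:HMS} for this family $(\psi_u)$.
\end{conv}

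By equivariance, $\pi_S(P_u)$, $\rho^{L_u}_S$ and $\rho^{T_u}_S$ are uniformly close to the vertex $u$. Likewise, in $T_u$, a point $p\in P_u$ projects uniformly close to $\bar p$, and $\rho^{L_v}_{T_u}$ is uniformly close to the cone point of $A_v$.

\begin{lemma}[Heights]\label{lem:heights}
There are functions $h_u\colon X\to\R$, each the composite of $\pi_{L_u}$ with a uniform quasi-isometry $L_u\to\R$, such that $t_u(x,y)=h_u(y)-h_u(x)$ has the following properties. Here $x\in X$, $p,q\in P_u$ and $v\sim u$.
\begin{enumerate}
\item $t_u(x,z_u^kx)\approx k$, $t_u(x,z_v^kx)\approx0$, and $t_u(p,q)\approx\varphi_u(p,q)$.
\item If $w\notin\St(u)$, then $t_w(p,q)\approx0$. If $w\ne u$, then $d_{T_w}(p,q)\approx0$.
\item $t_v(p,q)\approx\lambda/\tau_v$, where $\lambda$ is the signed length of $[\bar p,\bar q]\cap A_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $p_u\in P_u$. By Theorem~\ref{thm:HMS}(ii), the assignment $\pi_{L_u}(p)\mapsto\varphi_u(p_u,p)$, for $p\in P_u$, extends up to uniform error to a uniform quasi-isometry $L_u\to\R$. This defines $h_u$, and (1) follows from Lemma~\ref{lem:basic}.

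For (2), apply partial realisation to $L_u$. Every $N_u$--translate of the resulting point has the same property, up to uniform error, and every point of $P_u$ is uniformly close to such a translate. So $\pi_V(P_u)$ is uniformly close to $\rho^{L_u}_V$ whenever $L_u\nest V$ or $L_u\trans V$. This covers the domains in (2).

For (3), note that $h_v$ is coarsely $Z_u$--invariant by (1). So on $P_u$ it agrees, up to uniform error, with a coarsely Lipschitz function $\bar h$ on $B_u$. By (1), the restriction of $\bar h$ to $A_v$ is uniformly close to an affine function of slope $1/\tau_v$. By (2), $\bar h$ is coarsely constant on every other axis $A_w$, since $X_{uw}\subset P_w$ and $w\notin\St(v)$.

It remains to show that $\bar h(a)\approx\bar h(a')$, where $a'$ is the projection of a vertex $a$ to $A_v$. Fix a large uniform $k$. Let $b$ be the last vertex of $[a',a]$ within distance $k$ of the cone point of $A_v$ in $\widehat B_u$. The segment $[a',b]$ is covered by at most $k+1$ edges and axes, and contains no edge of $A_v$. So $\bar h(a')\approx\bar h(b)$. If $b\ne a$, the rest of the segment stays far from the cone point in $\widehat B_u$, hence so does a geodesic with the same endpoints. Bounded geodesic image for $L_v\nest T_u$ gives $\bar h(b)\approx\bar h(a)$.
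\end{proof}

\begin{cor}\label{cor:estimates}
There are uniform constants $C_1,H_0$ such that the following hold for $p,q\in P_u$.
\begin{enumerate}
\item For each finite set $J$ of vertices of $Y$, we have $\sum_{w\in J}|t_w(p,q)|\le D_u(p,q)+C_1|J|$.
\item If $d_{T_u}(p,q)\le k$, there is a set $J$ of at most $C_1(k+1)$ neighbours of $u$ with $\ell_u(p,q)\le\sum_{w\in J}|t_w(p,q)|+C_1(k+1)$.
\item If $v\in\St(u)$ and $t_v(p,q)\ge H_0$, then $D_u(p,z_v^{\pm1}q)=D_u(p,q)\pm1$. If $t_v(p,q)\le-H_0$, then $D_u(p,z_v^{\pm1}q)=D_u(p,q)\mp1$.
\end{enumerate}
\end{cor}

\begin{proof}
For $w\sim u$, Lemma~\ref{lem:heights}(3) says that $|t_w(p,q)|$ is uniformly close to the total $\beta$--weight of the windows of $[\bar p,\bar q]$ in $A_w$. No window lies in two axes, so (1) follows from Lemma~\ref{lem:heights}.

For (2), cover $[\bar p,\bar q]$ by edges and axes, with their number linear in $k+1$, and let $J$ index these axes. The number of windows lying in none of them is also linear in $k+1$.

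In (3), the second statement follows from the first by exchanging $p$ and $q$. For $v=u$, the first statement follows from Lemma~\ref{lem:basic}(2). Let $v\sim u$. For large $H_0$, the geodesic $[\bar p,\bar q]$ follows $A_v$ positively for length more than $n+\tau_v$. Replacing $q$ by $z_v^{\pm1}q$ adds or removes exactly $\tau_v$ windows in $A_v$. Every other window is kept or translated by $z_v^{\pm1}$. So $\ell_u$ changes by $\pm1$, while the changes in the two terms of $\varphi_u$ cancel.
\end{proof}

\section{The chain metric}\label{sec:chain}

\subsection{Construction of the metric}
Let $K\ge1$ be an integer, to be fixed below.

\begin{defn}[Chains]
A \textbf{chain} from $x$ to $y$ consists of points $x=p_0,\dots,p_m=y$ of $X$ and vertices $u_1,\dots,u_m$ of $Y$, with $p_{i-1},p_i\in P_{u_i}$. We call $(p_{i-1},p_i)$ a \textbf{piece at} $u_i$. The \textbf{cost} of the chain is
\[\sum_{i=1}^m\big(K+D_{u_i}(p_{i-1},p_i)\big).\]
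Let $d(x,y)$ be the least cost of a chain from $x$ to $y$. A chain of that cost is \textbf{optimal}.
\end{defn}

Chains exist because $Y$ is connected. The function $d$ is a $G$--invariant metric with values in $\frac1N\Z$, and its balls are finite by Lemma~\ref{lem:basic}(3). So a bound on $d$ is equivalent to a bound on the word distance. In any chain, consecutive vertices $u_i$ are equal or adjacent.

\begin{prop}[Local geodesics]\label{prop:local}
For each $L\geq1$, if $K$ is large enough, then the vertices of every optimal chain form an $L$--local geodesic in $Y$.
\end{prop}

\begin{proof}
In this proof, $O(1)$ denotes a quantity bounded in terms of $L$, independently of $K$. Merging two consecutive pieces at the same vertex saves $K$ and adds at most $O(1)$, by Lemma~\ref{lem:basic}(3). So we may assume $u_i\ne u_{i+1}$.

Suppose $u_i,\dots,u_j$ is a shortest non-geodesic subpath, with $j-i\le L$. Let $v_0=u_i,v_1,\dots,v_k=u_j$ be a geodesic, so $k<j-i$. No $u_l$ with $i<l<j$ equals any $v_s$: otherwise minimality gives $l-i=s$ and $j-l=k-s$.

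Put $p=p_i$ and $q=p_{j-1}$. Let $\Sigma$ be the sum of the terms $D_{u_l}$ over the pieces between $p$ and $q$, that is, over $i<l<j$. None of these pieces is at $v_s$, so Lemma~\ref{lem:heights}(2) gives $d_{T_{v_s}}(p,q)=O(1)$ for each $s$. We build a chain from $p$ to $q$ with vertices $v_0,\dots,v_k$, whose $D$--terms add up to at most $\Sigma+O(1)$.

\textbf{The competing chain.} Put $q_0=p$ and $q_{k+1}=q$. For $1\le s\le k$, Lemma~\ref{lem:heights}(1) lets us choose $q_s\in X_{v_{s-1}v_s}$ with
\[h_{v_{s-1}}(q_s)\approx h_{v_{s-1}}(q),\qquad h_{v_s}(q_s)\approx h_{v_s}(p).\]
Then $(q_s,q_{s+1})$ is a piece at $v_s$, for $0\le s\le k$. We estimate its coordinates using Lemma~\ref{lem:heights}.
\begin{enumerate}[(a)]
\item $\varphi_{v_s}(q_s,q_{s+1})=t_{v_s}(p,q)+O(1)$, by the choice of the points.
\item $d_{T_{v_s}}(q_s,q_{s+1})=O(1)$, since each of the other pieces moves boundedly in $T_{v_s}$.
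\item $t_{v_{s\pm1}}(q_s,q_{s+1})=O(1)$, whenever $v_{s\pm1}$ is defined. Indeed, the earlier pieces are at vertices outside $\St(v_{s+1})$, so $h_{v_{s+1}}(q_s)=h_{v_{s+1}}(p)+O(1)=h_{v_{s+1}}(q_{s+1})+O(1)$. For $v_{s-1}$, use the later pieces and $q$.
\item Any other neighbour $w$ of $v_s$ is off the geodesic. It is adjacent to no other $v_{s'}$, because $Y$ has no cycles of length $3$ or $4$. Hence $t_w(q_s,q_{s+1})=t_w(p,q)+O(1)$.
\end{enumerate}
By (b)--(d) and Corollary~\ref{cor:estimates}(2), there are sets $J_s$ of size $O(1)$, consisting of neighbours of $v_s$ off the geodesic, such that
\[\ell_{v_s}(q_s,q_{s+1})\le\sum_{w\in J_s}|t_w(p,q)|+O(1).\]
These sets are pairwise disjoint by (d). Let $J$ be their union together with $\{v_0,\dots,v_k\}$. Using (a), and then Corollary~\ref{cor:estimates}(1) on each original piece between $p$ and $q$, we get
\[\sum_{s=0}^kD_{v_s}(q_s,q_{s+1})\le\sum_{w\in J}|t_w(p,q)|+O(1)\le\Sigma+O(1).\]

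\textbf{Comparison.} Substitute the new chain for the old one between $p$ and $q$, and merge its end pieces with the pieces at $u_i$ and $u_j$. This replaces $j-i+1$ pieces by $k+1$ pieces and raises the sum of the $D$--terms by at most $O(1)$. For large $K$ the cost goes down, a contradiction.
\end{proof}

\begin{conv}
We fix $L$ such that $L$--local geodesics in $Y$ are injective uniform quasigeodesics \cite[III.H.1.13]{BH}, and then fix $K$ as in Proposition~\ref{prop:local}. Uniform constants may now depend on $K$.
\end{conv}

\subsection{Tracks and twists}

\begin{defn}[Alignment]
A triple $(x,o,y)$ is \textbf{$r$--aligned} if, in every domain $V$, the projection of $o$ lies within $r$ of $[x,y]_V$.
\end{defn}

We fill in a piece $(p,q)$ at $u$ by moving first along the tree and then along the centre. For each vertex $a$ of $[\bar p,\bar q]$, in order, choose $c\in P_u$ with $\bar c$ uniformly close to $a$ and $|\varphi_u(p,c)|\le1$. Take the last of these points in $Z_uq$, and continue from it to $q$ by applying $z_u$ or $z_u^{-1}$ repeatedly. Listing the points $p_i$ of a chain together with these intermediate points gives its \textbf{track}.

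Consecutive points of a track are uniformly close. By \eqref{eq:defect}, there is a uniform $C_0$ such that
\begin{equation}\label{eq:track}
\Delta_c(p,q)\le C_0
\end{equation}
for each track point $c$ of a piece $(p,q)$. Moreover $(p,c,q)$ is uniformly aligned. For $L_w$ and for $T_w$ with $w\neq u$, this is Lemma~\ref{lem:heights}. For $T_u$ it follows from the description of geodesics in $\widehat B_u$, and $\pi_S(P_u)$ is uniformly bounded.

\begin{prop}\label{prop:tracks}
There are uniform constants $r_0,H_1$ such that:
\begin{enumerate}
\item if $c$ is on the track of an optimal chain from $x$ to $y$, then $(x,c,y)$ is $r_0$--aligned;
\item if $t_u(x,y)\ge H_1$, then $d(x,z_u^{\pm1}y)=d(x,y)\pm1$. If $t_u(x,y)\le-H_1$, the same holds with the signs on the right reversed.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an optimal chain. Its vertices form a uniform quasigeodesic in $Y$, which gives alignment in $S$.

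Let $V$ be $T_u$ or $L_u$. Call a piece \emph{active} if it is at $u$, when $V=T_u$, or at a vertex of $\St(u)$, when $V=L_u$. There are uniformly boundedly many active pieces, and at most one when $V=T_u$.

Any run of consecutive inactive pieces has uniformly bounded projection to $V$. To see this, split the run into an initial part far from $u$ in $Y$, a middle part with boundedly many pieces, and a final part far from $u$. Bounded geodesic image for $V\nest S$ controls the outer parts, and Lemma~\ref{lem:heights}(2) controls the middle. This gives alignment in $T_u$.

Let $V=L_u$, and suppose that active pieces numbered $i<j$ change $h_u$ by at least $H_0$ in opposite directions. Say piece $i$ increases $h_u$; in the other case exchange $z_u$ and $z_u^{-1}$. Apply $z_u^{-1}$ to $p_i,\dots,p_{j-1}$ and to $u_i,\dots,u_j$. Since $z_u$ fixes $u_i$ and $u_j$, the result is a chain from $x$ to $y$. By Corollary~\ref{cor:estimates}(3), its cost is lower by $2$, which is impossible. So all active pieces that change $h_u$ by at least $H_0$ do so in the same direction. Hence $h_u$ is monotone along the track up to uniform error, and (1) follows.

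For (2), if $t_u(x,y)$ is large enough, then some active piece $(p_{i-1},p_i)$ has $t_u(p_{i-1},p_i)\ge H_0$. Applying $z_u^{\pm1}$ to the chain from $p_i$ onwards gives $d(x,z_u^{\pm1}y)\le d(x,y)\pm1$. The same argument for the pair $(x,z_u^{\pm1}y)$ gives the reverse inequality. The last statement follows by exchanging $x$ and $y$.
\end{proof}

\section{The geometry of the chain metric}\label{sec:geometry}

Gromov products in this section refer to $d$. Our goal is the following.

\begin{prop}\label{prop:types}
For each $r$ there is $C(r)$ such that every $r$--aligned triple satisfies $(x|y)_o\le C(r)$. Moreover, for each $o$ and $r$ there is a map $\theta$ from $X$ to a finite set such that $(x|y)_o=(x|y')_o$ whenever $(x,o,y)$ and $(x,o,y')$ are $r$--aligned and $\theta(y)=\theta(y')$.
\end{prop}

\subsection{Bottlenecks}
For $o\in X$ and $R_0\ge0$, define
\[\mathcal U(o,R_0)=\big\{u : d_{L_w}(o,\rho^{L_u}_{L_w})\le R_0\text{ for all }w\notin\St(u)\big\}.\]
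One should think of these as the vertices $u$ for which $P_u$ passes near $o$.

\begin{lemma}[Bottleneck]\label{lem:bottleneck}
For each $r$ there is $R_0$ such that for each $H$ there is $R$ with the following property. Suppose $(x,o,y)$ is $r$--aligned, and $|t_u(o,x)|,|t_u(o,y)|\le H$ for all $u\in\mathcal U(o,R_0)$. Then the track of every optimal chain from $x$ to $y$ passes within $R$ of $o$.
\end{lemma}

\begin{proof}
Call a track point $c$ \emph{$M$--early} in $V$ if $d_V([x,c]_V,[o,y]_V)\ge M$, and \emph{$M$--late} in $V$ if $d_V([x,o]_V,[c,y]_V)\ge M$. By Lemma~\ref{lem:crossing},
\begin{equation}\label{eq:cross}
\text{if $c$ is $M_0$--early in $U$ and $M_0$--late in $V$, then $U\perp V$.}
\end{equation}
Choose $R_0$ large compared with $r$ and $M_0$, and write $\mathcal U=\mathcal U(o,R_0)$. Choose $M\ge M_0$ large compared with $H$ and $E$.

\medskip
\noindent\textbf{Claim.} If $c$ is $M$--early in $L_u$, then $c$ is $M_0$--early in $L_w$ for some $w\notin\St(u)$. The same holds for ``late''.

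\medskip
Indeed, both $x$ and $c$ are at distance at least $M$ from $o$ in $L_u$. Thus $|t_u(o,x)|>H$, so $u\notin\mathcal U$. Choose $w\notin\St(u)$ with $d_{L_w}(o,\rho^{L_u}_{L_w})>R_0$. By consistency, $\rho^{L_w}_{L_u}$ is close to $o$ in $L_u$, and hence far from $x$ and $c$. By consistency again, $x$ and $c$ are both within $E$ of $\rho^{L_u}_{L_w}$ in $L_w$. So in $L_w$ the point $c$ is uniformly close to $x$, while $o$ is far from $x$ and within $r$ of $[x,y]_{L_w}$. For large $R_0$, this makes $c$ an $M_0$--early point in $L_w$. Exchanging $x$ and $y$ gives the other statement, and the Claim is proved.

\medskip
In each domain, both $o$ and any track point $c$ project near $[x,y]_V$, by Proposition~\ref{prop:tracks}(1). By uniqueness, for each $M'$ there is $R$ such that a track point farther than $R$ from $o$ is $M'$--early or $M'$--late in some domain. Suppose all track points are this far from $o$. The point $x$ is never late and $y$ is never early, so some $M'$--early track point is followed by an $M'$--late one. If $M'$ is large compared with $M$, the first of these, $c$, is $M$--early in some $U$ and $M$--late in some $V$. By \eqref{eq:cross}, $U\perp V$.

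\textbf{Case 1:} $\{U,V\}=\{L_u,T_u\}$. The Claim and \eqref{eq:cross} give $L_w\perp T_u$ for some $w\ne u$, contradicting Theorem~\ref{thm:HMS}.

\textbf{Case 2:} $U=L_u$ and $V=L_v$, with $u\sim v$. By the Claim, $c$ is $M_0$--early in some $L_w$ with $w\notin\St(u)$, and $M_0$--late in some $L_{w'}$ with $w'\notin\St(v)$. By \eqref{eq:cross}, $v\sim w\sim w'\sim u$. So $u,v,w,w'$ form a $4$--cycle in $Y$, a contradiction.
\end{proof}

\subsection{Finitely many types}
The next lemma lets us arrange the hypothesis of Lemma~\ref{lem:bottleneck}.

\begin{lemma}[Unwinding]\label{lem:unwind}
For each $r$ there are $r'$ and $H_2$ with the following property. Suppose $(x,o,y)$ is $r$--aligned and $y'=z_u^{-k}y$, with $k\ge0$. If $t_u(o,y')\ge H_2$, then $(x,o,y')$ is $r'$--aligned and $(x|y')_o=(x|y)_o$. The same holds when $k\le0$ and $t_u(o,y')\le-H_2$.
\end{lemma}

\begin{proof}
We treat $k\geq0$. Alignment in $L_u$ bounds $t_u(x,o)$ from below in terms of $r$. So, for large $H_2$, the numbers $t_u(o,z_u^{-j}y)$ and $t_u(x,z_u^{-j}y)$ are large for all $0\le j\le k$. By Proposition~\ref{prop:tracks}(2), replacing $y$ by $y'$ lowers both $d(o,y)$ and $d(x,y)$ by $k$. The Gromov product is therefore unchanged.

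We check alignment in each domain $V$. For $V=L_u$ it follows from the same inequalities.

If $V\perp L_u$, then $Z_u$ has uniformly bounded orbits in $V$, so $d_V(y,y')\approx0$.

Suppose $V\trans L_u$. If $\rho^V_{L_u}$ is more than $E$ from both $y$ and $y'$, then $d_V(y,y')\approx0$ by consistency. Otherwise it is more than $E$ from both $x$ and $o$, so $d_V(x,o)\approx0$. In either case we have alignment in $V$.

Suppose $L_u\nest V$, and write $\rho=\rho^{L_u}_V$. By bounded geodesic image, $[o,y]_V$ and $[x,y']_V$ pass near $\rho$. Since $o$ is near $[x,y]_V$ and $\rho$ is near $[o,y]_V$, the point $o$ is near a geodesic from $x$ to $\rho$. So it is near $[x,y']_V$. All these bounds depend only on $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:types}]
Let $r_1$ bound the alignment constants that arise from $r$ by at most four applications of Lemma~\ref{lem:unwind}. Take $R_0$ from Lemma~\ref{lem:bottleneck} for $r_1$, and put $\mathcal U=\mathcal U(o,R_0)$.

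If $u,w\in\mathcal U$ are distinct and non-adjacent, then for any $y$, consistency bounds one of $|t_u(o,y)|$ and $|t_w(o,y)|$ in terms of $R_0$. Choose $H$ larger than this bound, larger than the relevant constants $H_2$, and large compared with the errors in Lemma~\ref{lem:heights}(1). Then
\begin{equation}\label{eq:heavy}
\text{for each $y$, the vertices $u\in\mathcal U$ with $|t_u(o,y)|\ge H$ are pairwise adjacent.}
\end{equation}

\noindent\textbf{Step 1: Normalisation.} We assign to each $y\in X$ a point $y^*$ with $|t_u(o,y^*)|\le4H$ for all $u\in\mathcal U$. If some $u\in\mathcal U$ has $|t_u(o,y)|>3H$, apply a power of $z_u$ to $y$ to bring this number into $[2H,3H]$, keeping the sign of $t_u$. If afterwards some $v\in\mathcal U$ has $|t_v|>3H$, do the same for $v$. In that case $v\sim u$ by \eqref{eq:heavy}, so $|t_u|$ remains in $[H,4H]$. Every other $w\in\mathcal U$ then has $|t_w|<H$, by \eqref{eq:heavy} and the absence of triangles. Let $y^*$ be the result of these at most two moves.

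Let $(x,o,y)$ be $r$--aligned. By Lemma~\ref{lem:unwind}, applied at most twice at each end, $(x^*,o,y^*)$ is $r_1$--aligned and $(x^*|y^*)_o=(x|y)_o$. Let $R$ be given by Lemma~\ref{lem:bottleneck} for $r_1$ and $4H$. Call a pair of points \emph{good} if it is joined by an optimal chain whose track passes within $R$ of $o$. Then $(x^*,y^*)$ is good.

Since $x^*$ depends only on $x$ and $y^*$ only on $y$, it suffices to prove both assertions for good pairs, and then to precompose the map $\theta$ with $y\mapsto y^*$.

\medskip
\noindent\textbf{Step 2: The bound.} Let $(x,y)$ be good. If $x=y$, then $(x|y)_o=d(o,y)\le R$. Otherwise an optimal chain has a piece $(p,q)$, at some vertex $u$, with a track point $c$ satisfying $d(o,c)\le R$. Put
\[a=d(x,p)+D_u(p,c)-d(x,o),\qquad b=D_u(c,q)+d(q,y)-d(o,y).\]
Since $d\le K+D_u$ on $P_u$, we have $a,b\ge-R-K$. Optimality gives $d(x,y)=d(x,p)+K+D_u(p,q)+d(q,y)$, that is,
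\begin{equation}\label{eq:cut}
-2(x|y)_o=a+b+K-\Delta_c(p,q).
\end{equation}
With \eqref{eq:track}, this yields $2(x|y)_o\le2R+K+C_0$, which is the first assertion. Since $(x|y)_o\ge0$, it also yields $b\le R+C_0$.

\medskip
\noindent\textbf{Step 3: The types.} Consider the finitely many triples $(c,u,s)$ in which $d(o,c)\le R$, $c\in P_u$, and $s$ is a value of the map $\sigma$ given by Lemma~\ref{lem:germs} for $c$, $u$ and $C_0$. For each of them, define
\[b_{c,u,s}(y)=\min\big\{D_u(c,q)+d(q,y)-d(o,y): q\in P_u,\ \sigma(q)=s\big\}\ \ge\ -R-K.\]
Let $\theta(y)$ record all the numbers $\min\{b_{c,u,s}(y),R+C_0+1\}$, and also the point $y$ itself if $d(o,y)\le R$. These numbers lie in a bounded subset of $\frac1N\Z$, so $\theta$ takes finitely many values.

Suppose $(x,y)$ and $(x,y')$ are good and $\theta(y)=\theta(y')$. If $x$ equals $y$ or $y'$, then $y=y'$ and we are done. Otherwise use the notation of Step 2 for $(x,y)$. Since $b\le R+C_0$, there is $q'\in P_u$ with $\sigma(q')=\sigma(q)$ and
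\[D_u(c,q')+d(q',y')-d(o,y')\le b.\]
By Lemma~\ref{lem:germs}, $\Delta_c(p,q')=\Delta_c(p,q)$. Compare \eqref{eq:cut} with the inequality
\[d(x,y')\le d(x,p)+K+D_u(p,q')+d(q',y').\]
This gives $(x|y')_o\ge(x|y)_o$. Exchanging $y$ and $y'$ gives equality.
\end{proof}

\subsection{Obtaining the Helly property}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We distinguish three cases.

\smallskip
\noindent\textbf{Connected, with at least three vertices:} This is the setting of Convention~\ref{conv:G}. The group $G$ acts freely, with finitely many orbits, on $(X,Nd)$, which has integer distances and finite balls. We check the conditions of Theorem~\ref{thm:criterion}, taking for $\mu$ the median of the hierarchical structure. The factor $N$ only affects the constants.

(I) If $c$ is on the track of an optimal chain from $x$ to $y$, then $d(x,c)+d(c,y)\le d(x,y)+K+C_0$, by \eqref{eq:track}. Consecutive track points are uniformly close, so $d(x,c)$ can be chosen uniformly close to any $s\in[0,d(x,y)]$.

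(II) The median of three points is uniformly aligned between any two of them, so this is the first assertion of Proposition~\ref{prop:types}.

(III) Let $m_{ij}=\mu(o,x_i,x_j)$ and $m=\mu(o,m_{12},x_3)$. Approximating four points of a hyperbolic space by a tree gives, for each domain $V$ and $\{i,j,k\}=\{1,2,3\}$,
\[d_V(m,m_{ij})\approx d_V\big([x_i,x_j]_V,[o,x_k]_V\big).\]
Suppose that for each of the three pairs $\{i,j\}$ the right side were at least $M_0$ in some domain. By Lemma~\ref{lem:crossing}, these three domains would be pairwise orthogonal, which is impossible. So for one pair $d_V(m,m_{ij})$ is uniformly bounded for all $V$, and uniqueness bounds $d(m,m_{ij})$.

(IV) If $(x|y)_o\le r$, then (II) and \eqref{eq:median} bound $d(o,\mu(o,x,y))$ in terms of $r$. So $(x,o,y)$ is aligned, with a constant depending only on $r$. The second assertion of Proposition~\ref{prop:types} now applies.

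Hence $A_\Gamma$ is Helly.

\smallskip
\noindent\textbf{A vertex or an edge:} Here $A_\Gamma$ has finite type, so it is Helly by \cite{HO:Helly}.

\smallskip
\noindent\textbf{Disconnected:} The group $A_\Gamma$ is the free product of the Artin groups on the components of $\Gamma$, which again have large and hyperbolic type. A free product of finitely many Helly groups is Helly \cite{CCGHO}.
\end{proof}

\end{document}
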